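# Minimal complexity is minimal volume for cusped hyperbolic 3-manifolds with geodesic boundary

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Hyperbolic 3-manifolds here are connected, orientable, complete and of finite volume, with totally geodesic (possibly empty) boundary. A *cusp* is a torus cusp. Let $v_3=1.01494\ldots$ and $v_8=3.66386\ldots$ be the volumes of the regular ideal tetrahedron and octahedron.

Frigerio, Martelli and Petronio [FMP] showed that a manifold bounded by a surface of genus $g\ge2$ and $k$ tori needs at least $g+k$ tetrahedra in any ideal triangulation. The class $\mathcal M_{g,k}$ attaining this bound is nonempty exactly when $g>k$, or $g=k$ is even. Its members are hyperbolic, with a common volume $V_{g,k}$. In §2 we define $V_{g,k}$ for all $0\le k\le g$.

Ekanayake, Forester and Miller [EFM] classified $\mathcal M_{k,k}$ and $\mathcal M_{k+1,k}$. They were motivated by the apparent agreement between minimal complexity and minimal volume. Their Question 1.8 asks whether these manifolds minimize volume among $k$-cusped manifolds with connected geodesic boundary.

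**Previous results.** These are the best results known to me; I could not search the literature.

- The class $\mathcal M_{g,k}$ is known to minimize volume for $(g,k)=(2,0)$ (Kojima–Miyamoto [KM]), for $k=0$ and all $g$ (Miyamoto [Mi]), and for $(2,1)$ (Ekanayake's thesis, as reported in [EFM]).
- Miyamoto proved $\operatorname{vol}M\ge\frac{v_8}{2}|\chi(\partial M)|$, allowing noncompact boundary.
- For $k$ cusps and empty boundary, the general bound is Adams's $\operatorname{vol}M\ge kv_3$ [Ad]. The minimum is known for $k=1,2,4$ (Cao–Meyerhoff, Agol, Yoshida).

**New results.** The main theorem says that the two notions of minimality agree for every nonempty class $\mathcal M_{g,k}$.

**Theorem A.** *Let $g\ge2$ and $0\le k\le g$. Let $M$ be a hyperbolic 3-manifold with at least $k$ cusps and compact, possibly disconnected, boundary with $\chi(\partial M)=2-2g$. Then*
$$\operatorname{vol}M\ge V_{g,k},$$
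*with equality if and only if $M\in\mathcal M_{g,k}$.*

Thus the classification in [EFM] is a classification of volume minimizers. Their question leaves the genus free, and in that form it has the following complete answer.

**Theorem B.** *Consider hyperbolic 3-manifolds with $k$ cusps and nonempty compact boundary.*

1. *For $k=1,2$, the unique member of $\mathcal M_{2,k}$ is the unique one of least volume. For $k=2$ this volume is $9.1344\ldots$.*
2. *For every $k\ge3$, there is one with connected boundary whose volume is less than $V_{g,k}$ for all $g\ge k$.*

The method also strengthens the inequalities of Miyamoto and Adams.

**Theorem C.** *If $M$ has $k$ cusps and nonempty, possibly noncompact, boundary, then*
$$\operatorname{vol}M\ge \frac{v_8}{2}|\chi(\partial M)|+c_0k,\qquad c_0=5v_3-v_8=1.4108\ldots$$
*Equality is attained for every positive even value of $|\chi(\partial M)|$ that is at least $2k$.*

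**Theorem D.** *If $M$ has empty boundary and $k\ge5$ cusps, then*
$$\operatorname{vol}M\ge \frac{\pi v_3}{\sqrt3}\,k>1.84\,k.$$

Theorem D fails for $k=4$, where the minimum is $2v_8$. I do not determine the minimum for compact boundary when $\mathcal M_{g,k}$ is empty.

**Method.** We refine Miyamoto's packing argument, which follows Rogers and Böröczky, by keeping its error term as a positive measure on $M$. We then show that each cusp carries at least as much of this measure as a model cusp does.

Cusps far from the boundary are controlled by a paradoxical decomposition. That idea is due to Culler and Shalen [CS], and I recall Agol [Ag] using it for $\mathbb Z^2*\mathbb Z$. All numerical estimates below are evaluations of elementary functions.

## 2. The model pieces

For $r\ge0$ put $q=\cosh r$, and define $\alpha,\beta\in[0,\pi/3)$ by
$$\cosh 2r=\frac{\cos\alpha}{2\cos\alpha-1},\qquad \sin\beta=\sqrt3\,\sin\frac\alpha2 .$$
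Both angles increase with $r$. Differentiating shows that $\beta$ is a convex function of $\alpha$, and $\alpha/2\le\beta\le\alpha$.

Let $T$ be the regular truncated tetrahedron with dihedral angle $\alpha$. Its internal edges have length $2r$, and its truncation triangles have total area $4\pi-12\alpha$. Write $V$ for its volume.

Let $T'$ be the tetrahedron with one ideal and three truncated vertices, with angle $\pi/3$ along the edges at the ideal vertex and $\beta$ along the other three internal edges. The latter also have length $2r$.

Two copies of $T'$ glue around a cusp to form a *block*. In the upper half-space, the truncation planes of the block are the hemispheres of radius $1/q$ centred on a hexagonal lattice of minimal distance $2$. The block has truncation area $4\pi-12\beta$. Write $U$ for its volume.

At $r=0$ the compact internal edges become ideal points. Then $T$ is the regular ideal octahedron, and the block has volume $6\mathrm L(\pi/6)+6\mathrm L(\pi/3)=5v_3$, where $\mathrm L$ is Lobachevsky's function. Schläfli's formula gives
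$$V=v_8-6\int_0^\alpha r\,d\alpha,\qquad U=5v_3-6\int_0^\beta r\,d\beta. \tag{1}$$
In particular, $v_8-V\le6r\alpha$.

For $g\ge2$ and $0\le k\le g$, let $r_{g,k}$ solve $(g-k)\alpha+k\beta=\pi/3$, and set
$$V_{g,k}=(g-k)V(r_{g,k})+kU(r_{g,k}).$$
By [FMP], every member of $\mathcal M_{g,k}$ is built from $g-k$ copies of $T$ and $k$ blocks with this parameter, so it has volume $V_{g,k}$.

By (1), $V_{g,k}$ is strictly increasing in $g$. At $r_{g,k}$ we have $\beta\le\pi/(3g)\le\pi/6$, so we only need the range
$$1\le q^2\le 9/8,\qquad\text{equivalently }0\le\beta\le\pi/6. \tag{2}$$

## 3. Cusp neighbourhoods of area π

**Proposition 1.** *Suppose $M$ has nonempty boundary or at least five cusps. At each rank-two parabolic fixed point, take the open horoball whose boundary has area $\pi$ modulo the stabilizer. These horoballs are pairwise disjoint.*

*Proof.* Let $P_1,P_2$ be the stabilizers of two distinct such points, and let $G=\langle P_1,P_2\rangle$.

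*The limit set of $G$ has measure zero.* If $\partial M\neq\emptyset$, this follows from Ahlfors's theorem, since $\pi_1M$ is geometrically finite of infinite covolume.

Otherwise $G$ has infinite index, because $b_1(G)\le4$ while every finite cover of $M$ has $b_1\ge5$. By tameness (Agol, Calegari–Gabai) and Canary's covering theorem, $G$ is geometrically finite or a virtual fibre group. A virtual fibre group contains no $\mathbb Z^2$, so Ahlfors's theorem applies again.

*We have $G=P_1*P_2$.* The manifold $\mathbb H^3/G$ is the interior of a compact aspherical manifold $N$. It has infinite volume, so $\partial N$ has a component of genus at least $2$. Also, $b_1(N)$ is at least the total genus of $\partial N$.

If $P_1$ and $P_2$ were conjugate in $G$, we would get $3\le b_1(N)\le2$. So they correspond to distinct boundary tori. It follows that $b_1(N)=4$ and that $\partial N$ consists of these two tori and a surface of genus two. Hence $\chi(N)=-1$, $b_2(N)=2$, and the tori span $H_2(N;\mathbb Q)$.

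Thus $P_1*P_2\to G$ is an isomorphism on $H_1(\,\cdot\,;\mathbb Q)$ and onto on $H_2(\,\cdot\,;\mathbb Q)$. By Stallings's theorem [St], its kernel lies in every term of the rational lower central series. The right-angled Artin group $\mathbb Z^2*\mathbb Z^2$ is residually torsion-free nilpotent, so the kernel is trivial.

*The area estimate.* Let $P_1$ fix $\infty$ and $P_2$ fix $0$. Let $A_1,A_2$ be their coareas as translation groups in the coordinates $\zeta$ and $1/\zeta$.

Choose a measurable fundamental set $F$ for $G$ on its domain of discontinuity $\Omega$. Let $X$ be the union of the sets $\gamma F$ over reduced words $\gamma$ that begin with a nontrivial element of $P_2$. The $P_1$-translates of $X$ are disjoint, and so are the $P_2$-translates of $\Omega\setminus X$. Therefore
$$A_1\ge|X|,\qquad A_2\ge\int_{\mathbb C\setminus X}|\zeta|^{-4}\ge\frac{\pi^2}{|X|}.$$
The last step holds because, for given $|X|$, the integral is least when $X$ is a disc about $0$.

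So $A_1A_2\ge\pi^2$. The first horoball lies above height $\sqrt{A_1/\pi}$ and the second has diameter $\sqrt{\pi/A_2}$, so they are disjoint. ∎

**Proof of Theorem D.** We obtain $k$ disjoint cusp neighbourhoods, each of volume $\pi/2$. By Böröczky's horoball packing bound [Bö], they occupy at most the fraction $\sqrt3/(2v_3)$ of $M$. ∎

## 4. The excess measure

Now let $\partial M\ne\emptyset$. The universal cover $\widetilde M\subset\mathbb H^3$ is the complement of disjoint half-spaces, bounded by the *boundary planes*. Fix $r$ satisfying (2) such that any two boundary planes are at distance at least $2r$. The value $r=0$ is always allowed. Define
$$t_1=r,\qquad\cosh^2t_2=\tfrac43q^2,\qquad \cosh^2t_3=\tfrac32q^2,\qquad u_i=\tanh t_i .$$

**Lemma 2.** *If a point is within distance $t$ of $n\in\{3,4\}$ of the half-spaces, then $t\ge t_n$. If it is at distance exactly $t_3$ from at least four of them, then there are exactly four, at mutual distance $2r$.*

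*Proof.* Shrink each half-space along the perpendicular through the point until its distance is exactly $t$. Mutual distances do not decrease. Two such half-spaces, seen in unit directions $w_i,w_j$, are at a distance $d$ given by
$$\cosh(d/2)=\tfrac12|w_i-w_j|\cosh t.$$
Now use $\sum_{i<j}|w_i-w_j|^2\le n^2$. In the equality case, any four of the directions form a regular tetrahedron. ∎

### Decomposing the boundary

Let $\Pi$ be a boundary plane. For $x\in\Pi$, let $x_t$ be the point at distance $t$ along the inward normal.

Let $\Pi_j$ be another boundary plane, at distance $2l_j$ from $\Pi$, and let $o_j\in\Pi$ be the foot of the common perpendicular. Then $x_t$ is within $t$ of the half-space behind $\Pi_j$ exactly when $\tanh t\ge h_j(x)$, where
$$h_j(x)=\tau_j\cosh d(x,o_j),\qquad \tau_j=\tanh l_j\ge u_1 .$$
If the planes are asymptotic, then $\tau_j=0$, the point $o_j$ is ideal, and $h_j$ is the exponential of a Busemann function. Discs about $o_j$ then mean horodiscs. In all cases $h_j$ is linear in the hyperboloid model.

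Put $u=\min(1,\inf_jh_j)$. The plane $\Pi$ is the unique nearest plane to $x_t$ exactly when $\tanh t<u(x)$. Hence
$$\operatorname{vol}M=\int_{\partial M}\Phi(u),\qquad \Phi(u)=\int_0^{\operatorname{artanh}u}\cosh^2t\,dt=\frac{d}{du}\Big(\frac u2\operatorname{artanh}u\Big).$$

Consider the part of the disc $\{h_j<u_3\}$ on which $u=h_j$. If $\tau_j\ge u_2$, then $u\ge u_2$ there.

If $\tau_j<u_2$, this part is the disc minus its intersections with the half-planes $\{h_i<h_j\}$. By Lemma 2, these caps are pairwise disjoint and miss $\{h_j<u_2\}$. Coning from $o_j$ divides what remains into isosceles triangles and circular sectors.

So, up to measure zero, $\{u<u_3\}$ is equivariantly partitioned into:

- regions on which $u\ge u_2$;
- isosceles triangles $\Delta(\tau,w)$, where $u$ equals $\tau\in[u_1,u_2)$ at the apex, $w\in[u_2,u_3)$ at the midpoint of the base, and $u_3$ at the ends of the base;
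- sectors on which $u$ runs from some $\tau\in[u_1,u_2)$ to $u_3$.

Call the circular sides of the sectors *free arcs*. Give them the measure
$$m=\frac{\text{length}}{\sqrt{u_3^2-\tau^2}},$$
which equals angle$/\tau$ when $\tau>0$. Polar coordinates give, for any function $\varphi$,
$$\int_{\rm sector}\varphi(u)=m(\text{arc})\int_\tau^{u_3}\varphi(u)\,du. \tag{3}$$

Put
$$\rho=\frac{V}{4\pi-12\alpha},\qquad \rho_0=\frac{v_8}{4\pi}=0.29156\ldots,\qquad \Phi_3=\Phi(u_3).$$
The symmetry planes of $T$ cut it into 24 solids. Each is the solid $\{x_t:\tanh t\le u(x)\}$ over half of $\Delta^*=\Delta(u_1,u_2)$. So $\rho$ is the mean of $\Phi(u)$ over $\Delta^*$. The triangle $\Delta^*$ has apex angle $\alpha$ and area $\pi/3-\alpha$.

Since $\rho\ge\Phi(u_1)\ge r$, equation (1) gives $4\pi\rho=V+12\alpha\rho\ge v_8$. Thus $\rho\ge\rho_0$.

Write $\bar\Phi(x,y)$ for the mean of $\Phi$ on $[x,y]$.

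**Lemma 3.** *The mean of $\Phi(u)$ over $\Delta(\tau,w)$ is at least $\rho$. Moreover,*
$$\bar\Phi(u_1,u_2)<\rho<\bar\Phi(u_1,u_3)<\Phi(u_2).$$

*Proof.* Sweep half the triangle by segments from the apex. At distance $y$ from the midpoint of the base, $u$ takes the value $Y=w\cosh y$. The swept area element is $\sqrt{w^2-\tau^2}\,dy/(Y+\tau)$.

Substitute $Y^2=(1-\xi^2)w^2+\xi^2u_3^2$, with $0\le\xi\le1$. The required mean becomes the average of $\bar\Phi(\tau,Y)$ with weight $\omega\,d\xi$, where $\omega=1/(Y(Y+\tau))$.

The function $\bar\Phi(\tau,Y)$ increases in $\tau$, $w$ and $\xi$. Both
$$\partial_\tau\log\omega=-\frac1{Y+\tau},\qquad \partial_w\log\omega=-(1-\xi^2)\frac wY\Big(\frac1Y+\frac1{Y+\tau}\Big)$$
increase in $\xi$. The derivative of the average in either parameter is
$$\mathbb E(\partial\bar\Phi)+\operatorname{Cov}(\bar\Phi,\partial\log\omega),$$
which is nonnegative by Chebyshev's inequality. This proves the first claim.

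The same description of the mean gives $\bar\Phi(u_1,u_2)<\rho<\bar\Phi(u_1,u_3)$. Finally, by (2),
$$\bar\Phi(u_1,u_3)\le\bar\Phi\big(\tfrac13,\sqrt{11/27}\big)<0.602<0.607<\Phi(\tfrac12)\le\Phi(u_2).\qquad∎$$

### A volume inequality and an area inequality

Let $W\subset M$ be the set of points at distance greater than $t_3$ from $\partial M$. Let $\|m\|$ be the total measure of the free arcs in $\partial M$, and put
$$e_1=\int_{u_1}^{u_3}(\Phi-\rho)\,du>0.$$
The function $\tau\mapsto\int_\tau^{u_3}(\Phi-\rho)$ is concave. By Lemma 3 it is larger at $u_2$ than at $u_1$, so it is at least $e_1$ on $[u_1,u_2]$. Summing over the partition gives
$$\operatorname{vol}M-\rho|\partial M|\ \ge\ \operatorname{vol}W+(\Phi_3-\rho)\,|\{u>u_3\}|+e_1\|m\|. \tag{4}$$

For $r>0$, put
$$a=\frac{\pi}{3\alpha}-1,\qquad e_2=u_3-u_1(1+a).$$
The triangle $\Delta^*$ has area $a\alpha$. It lies between the sectors of angle $\alpha$ that reach the levels $u_2$ and $u_3$. By (3), $0\le e_2\le u_3-u_2$.

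The larger sector minus $\Delta^*$ has area $e_2\alpha/u_1$, and the integral of $\Phi-\rho$ over it is $e_1\alpha/u_1$. Hence
$$e_1\le(\Phi_3-\rho)e_2. \tag{5}$$

Say that $r>0$ is *attained* if two boundary planes are at distance exactly $2r$. In that case,
$$|\partial M|-4\pi a\ \ge\ |\{u>u_3\}|+e_2\|m\|. \tag{6}$$

To prove (6), note that the ends of the common perpendicular give two distinct centres in $\partial M$ with $\tau=u_1$. Their total angle is $4\pi$. A sector of angle $\theta$ at either centre has area $a\theta+e_2m(\text{arc})$.

A triangle at either centre has the same legs as $\Delta^*$, of length $L$ say, and apex angle $\theta\le\alpha$. Its area has $\theta$-derivative
$$\frac{1-h^2}{1-2h\cos\theta+h^2}-1,\qquad h=\tanh^2(L/2).$$
So the area is concave in $\theta$, and hence at least $a\theta$.

Every other sector has area at least $(u_3-u_2)m(\text{arc})\ge e_2m(\text{arc})$. Summing proves (6).

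### Definition of the measure

For $\lambda\in[\rho_0,\rho]$, set
$$\kappa=\frac{\Phi_3-\lambda}{\cosh^2t_3},\qquad e=e_1+(\rho-\lambda)e_2 .$$
When $r=0$ we have $\lambda=\rho=\rho_0$, and all terms with the factor $\rho-\lambda$ are omitted.

Since $e_1\le\int_{u_2}^{u_3}(\Phi-\rho)$ and $u_3^2-u_2^2=1/(12q^2)$, we have
$$0<e\le(\Phi_3-\lambda)(u_3-u_2)=\frac{\kappa}{8(u_2+u_3)}. \tag{7}$$

Let $S$ be the image of $\{u>u_3\}$ under $x\mapsto x_{t_3}$. This map multiplies area by $\cosh^2t_3$. Let $\hat m$ be the push-forward of $m$ under the same map. The *excess measure* is the positive measure
$$\mathcal E_\lambda=\operatorname{vol}|_W+\kappa\operatorname{area}|_S+e\,\hat m .$$
By (4) and (6), **if $\lambda=\rho$, or if $r$ is attained, then**
$$\mathcal E_\lambda(M)\le\operatorname{vol}M-\rho|\partial M|+(\rho-\lambda)(|\partial M|-4\pi a). \tag{8}$$

Apply the same construction to a block. The symmetry planes of its two tetrahedra cut it into twelve solids. Each lies over a right triangle with $u=u_1,u_2,1$ at the vertices. That triangle consists of half of $\Delta^*$, a sector of angle $\beta-\alpha/2$, and a region where $u>u_3$.

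So (4) and (6) are equalities for the block, with total angle $12\beta$ in place of $4\pi$. The excess of the block is therefore
$$E_\lambda=U-\rho(4\pi-12\beta)+4\pi(\rho-\lambda)\Big(1-\frac\beta\alpha\Big)>0. \tag{9}$$

For $r=0$ this equals $c_0$. For $r>0$, equation (1) gives
$$E_{\rho_0}=U-v_8+\frac\beta\alpha(v_8-V)=c_0+6\Big(\frac\beta\alpha\int_0^\alpha r\,d\alpha-\int_0^\alpha r\,\frac{d\beta}{d\alpha}\,d\alpha\Big)\le c_0. \tag{10}$$
The last step is Chebyshev's inequality, since $r$ and $d\beta/d\alpha$ both increase.

## 5. The excess of a cusp

**Proposition 4.** *The cusps of $M$ have disjoint embedded neighbourhoods, each of $\mathcal E_\lambda$-measure at least $E_\lambda$.*

The proof occupies this section and also identifies the equality case.

### 5.1 Coordinates

Put a cusp at $\infty$ in the upper half-space $\{(x,z):x\in\mathbb C,\ z>0\}$. Let $\Lambda$ be its lattice, $A$ its coarea and $\mu$ its covering radius. The boundary planes are hemispheres. Normalize so that a largest one, $\Pi$, has centre $0$ and radius $1/q$. Put
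$$b=\sqrt{3/2},\qquad \sigma=bu_3=\sqrt{3/2-q^{-2}},\qquad\text{so that}\quad 1/\sqrt2\le\sigma\le\sqrt{11/18}<0.782 .$$

Take a boundary hemisphere with centre $\xi$ and radius $R/q$, where $R\le1$. The $t_3$-neighbourhood of its half-space is the Euclidean ball with centre $(\xi,R\sigma)$ and radius $Rb$. Call it a *ball of scale $R$*, and a *lattice ball* if $\xi\in\Lambda$. The lift of $W$ is the complement of all these balls.

The ball at $0$ has upper surface
$$z(p)=\sigma+\sqrt{3/2-p^2},\qquad p=|x|.$$
Put $p_*=2/\sqrt3$, $z_0=z(0)$, $z_1=z(1)$ and $z_*=z(p_*)$. Monotonicity in $\sigma$ gives
$$z_1\ge\sqrt2,\qquad z_*<1.19,\qquad z_0\le\sqrt3\,z_*,\qquad z_1^2<1.87z_* . \tag{11}$$

Every other hemisphere is at distance at least $2r$ from $\Pi$, which means
$$|\xi|^2\ge4R+(1-R)^2/q^2\ge4R.$$
So the shortest vector of $\Lambda$ has length $L\ge2$, and every non-lattice ball has $R\le\mu^2/4$.

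Considering rows of lattice points gives $4\mu^2\le L^2+A^2/L^2$, where $4\le L^2\le2A/\sqrt3$. By convexity in $L^2$,
$$\mu^2\le\max\Big\{1+\frac{A^2}{16},\ \frac{7A}{8\sqrt3}\Big\}. \tag{12}$$

*Over the unit disc, no other ball rises above height $z_1$.* This is clear for $R\le1/4$. For $R\ge1/4$, the height is at most
$$\sigma+\sqrt{\tfrac32R^2-(2\sqrt R-1)^2}.$$
The radicand has derivative $3R+2R^{-1/2}-4>0$ and equals $1/2$ at $R=1$, which proves the claim.

Suppose the highest ball over $x$ is the ball at $0$. Then the volume above it and the area of its surface contribute to $\mathcal E_\lambda$ the Euclidean density
$$f(p)=\frac1{z(p)^2}\Big(\frac12+\frac{\kappa b}{z(p)-\sigma}\Big).$$
This increases with $p$. A highest ball of scale $R$ contributes $R^{-2}f(|x-\xi|/R)$.

At $\lambda=\rho_0$ we have $2b\kappa=\sigma+\eta$, where
$$\eta=\frac{b(t_3-2\rho_0)}{\cosh^2t_3}.$$
This increases with $t_3$ on its range $[0.6584\ldots,0.7552\ldots]$, and $0.06<\eta<0.125$. In particular, $0<\kappa<3/8$ for all $\lambda\in[\rho_0,\rho]$.

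### 5.2 The neighbourhoods

Call the cusp *small* if $A\le4.4$, and *large* otherwise. Choose the horoball $B=\{z>H\}$, where
$$H=z_*\quad\text{for a small cusp},\qquad H=\sqrt{A/\pi}\quad\text{for a large cusp}.$$
In both cases $H\ge0.99z_*>1$, and $B$ is at distance $\log(qH)$ from $\partial\widetilde M$.

Two horoballs belonging to large cusps are disjoint by Proposition 1. Suppose instead that $B$ belongs to a small cusp, so that $\mu^2<2.223$ by (12).

Let $B'$ be any other chosen horoball, with centre $\xi$ and diameter $D$. After translating, $|\xi|\le\mu$. The distance from $B'$ to $\Pi$ is $\log\big(q(|\xi|^2-q^{-2})/D\big)$, and it is at least $\log(0.99qz_*)$. Hence
$$D\le\frac{\mu^2-q^{-2}}{0.99z_*}<z_*,$$
because
$$q^{-2}+0.99z_*^2=\frac53+\frac{2\sigma}{\sqrt6}-0.01z_*^2>2.229.$$
So all the chosen horoballs are disjoint.

### 5.3 Small cusps

A non-lattice ball has $R\le\mu^2/4<1/\sqrt3$. By (11), it lies strictly below height $z_*$. So only lattice balls meet $\overline B$.

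Let $P$ be the Voronoi cell of $0$ in $\Lambda$, and let $K=\{|x|<p_*\}$. Then $P\cap K$ is $K$ with at most six caps removed. The caps are disjoint, since an open disc of radius $p_*$ cannot contain three points at mutual distance at least $2$. The chord of each cap is at distance $d=p_*\cos\phi\ge1$ from $0$, where $0<\phi\le\pi/6$.

Above such a chord, the ball at $0$ meets a neighbouring lattice ball along an arc. The corresponding planes are at distance $2l$, with $\cosh l=qd<\cosh t_2$. So this arc is the image of a free arc in $\Pi$.

Let $m(\phi)$ be the measure of that free arc, and let $C(\phi)$ be the integral of $f$ over the cap. Then
$$\mathcal E_\lambda(B/\Lambda)\ge\int_Kf-\sum_{\rm caps}\big(C(\phi)-e\,m(\phi)\big). \tag{13}$$
The block has six caps, all with $\phi=\pi/6$. Writing $C^*$ and $m^*$ for their values,
$$E_\lambda=\int_Kf-6(C^*-em^*). \tag{14}$$

Put $s=2\sin\phi\le1$. We prove three estimates.

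**(a) $C(\phi)\le sC^*$.** A circle of radius $p<p_*$ that meets the cap does so in an arc of half-angle $\theta$, where
$$\frac{\sin^2\theta}{\sin^2\phi}=1-\Big(\frac{p_*^2}{p^2}-1\Big)\cot^2\phi.$$
Both this ratio and $\theta/\sin\theta$ increase with $\phi$. Hence so does $\theta/\sin\phi$. Integrating in $p$ gives (a).

**(b) $m(\phi)\ge sm^*$.** Projection to $\Pi$ commutes with rotation about the vertical axis. The ends of the free arc therefore subtend the angle $2\phi$ at the top of $\Pi$. Their distance from the top has hyperbolic sine $p_*/(z_*\cosh t_3)$. So they are at distance $2\chi$ from each other, where
$$2\sinh\chi=\frac{sp_*}{z_*bq}.$$

Let the arc have radius $\varrho$ and half-angle $\psi$, so that $\sin\psi=\sinh\chi/\sinh\varrho$. Put $G(y)=\arcsin(y)/y$, with $G(0)=1$. The arc has length at least $2\sinh\chi\,G(\sin\psi)$, with equality if $\psi\le\pi/2$. This includes horocyclic arcs, with $\psi=0$. Also,
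$$u_3^2-\tau^2=\frac{1}{q^2d^2}-\frac{2}{3q^2}=\frac{1+2s^2}{3q^2(4-s^2)}.$$
For the block, $\psi=\beta-\alpha/2\le\pi/12$. With $y=\sin(\beta-\alpha/2)$ we obtain
$$m(\phi)\ge\frac{2s\,G(\sin\psi)}{bz_*}\sqrt{\frac{4-s^2}{1+2s^2}},\qquad m^*=\frac{2G(y)}{bz_*}. \tag{15}$$

Since $\cosh\varrho=u_3/\tau$, the radius $\varrho$ is largest for the block. Thus $\sin\psi\ge sy$.

The function $G\ge1$ is increasing and is convex in $y^2$. Moreover $yG'(y)\le\sec(\pi/12)-1<0.04$. Therefore
$$\frac{G(y)}{G(sy)}\le1+0.02(1-s^2)\le\sqrt{2-s^2}\le\sqrt{\frac{4-s^2}{1+2s^2}},$$
and (b) follows from (15).

**(c) $C^*>em^*$.** The cap has area $2\pi/9-1/\sqrt3>0.12$. Using $\kappa<3/8$ and (11),
$$C^*>0.12f(1)=\frac{0.12(\frac12+\sqrt3\kappa)}{z_1^2}>\frac{0.367\kappa}{z_1^2}>\frac{0.196\kappa}{z_*}.$$
On the other hand, $u_2+u_3\ge\frac12+\frac1{\sqrt3}$ and $G(y)<1.012$. So (7) and (15) give $em^*<0.192\kappa/z_*$.

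By (a) and (b), each term of the sum in (13) is at most $s(C^*-em^*)$. By (c) and (14), it follows that $\mathcal E_\lambda(B/\Lambda)\ge E_\lambda$. **Equality forces six caps with $s=1$, so that $\Lambda$ is hexagonal with minimal distance $2$.**

### 5.4 Large cusps

Here the inequality is strict even without the free arcs. Let $w$ be the volume of $W$ in $B/\Lambda$, and let $\Sigma$ be the area of $S$ there.

The quantity $w+\kappa\Sigma-E_\lambda$ is an affine function of $\lambda$. It therefore suffices to prove that it is positive at $\lambda=\rho_0$ and, when $r>0$, at the formal value $\lambda=\Phi_3>\rho$.

**The value $\lambda=\rho_0$.** By (10), it suffices to show that $w+\kappa\Sigma>1.411$. We have
$$f=\frac{z+\eta}{2z^2(z-\sigma)},\qquad I(p):=\int_{|x|<p}f=\pi\Big[\log\frac{z_0}{z(p)}+\eta\Big(\frac1{z(p)}-\frac1{z_0}\Big)\Big].$$
For fixed $p$, these decrease in $\sigma$ and increase in $\eta$. Substituting $\sigma=0.782$ and $\eta=0.06$ gives
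$$f(0)>0.209,\qquad f(1)>0.47,\qquad I(1)>0.969,\qquad I(\sqrt3/2)>0.639 .$$

Over a point where no ball rises above height $H$, the density is $1/(2H^2)=\pi/(2A)$. Over almost every other point it is at least $f(0)$. There are three cases.

*Case $4.4<A\le2\pi$.* Here $H\le z_1$, so the unit disc contributes at least $I(1)$. Elsewhere on the torus the density is at least $\pi/(2A)$. Indeed, a lattice ball contributes at least $f(1)>\pi/(2A)$. Also, (12) gives $\mu^4\le2A$ in this range, so a non-lattice ball contributes at least $16f(0)/\mu^4>\pi/(2A)$. Hence
$$w+\kappa\Sigma>0.969+\frac\pi2-\frac{\pi^2}{8.8}>1.418 .$$

*Case $2\pi<A\le7$.* Here $H<z(\sqrt3/2)$ and $\pi/(2A)>0.209$. Hence
$$w+\kappa\Sigma>0.639+0.209\Big(2\pi-\frac{3\pi}4\Big)>1.45 .$$

*Case $A>7$.* Here $w+\kappa\Sigma\ge\min\{\pi/2,\ 0.209A\}>1.46$.

**The value $\lambda=\Phi_3$.** Now $\kappa=0$, and $e\le0$ by (5). So by (14), $E_\lambda$ is at most the integral of $1/(2z(p)^2)$ over the regular hexagon of inradius $1$.

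Let $J$ be the integral of the same function over the unit disc. It is largest at $\sigma=1/\sqrt2$, which gives
$$J=\pi\Big[\log\frac{z_0}{z_1}-\sigma\Big(\frac1{z_1}-\frac1{z_0}\Big)\Big]<0.56.$$
By (11),
$$E_\lambda\le J+\frac{2\sqrt3-\pi}{2z_*^2}<J+\frac{1}{2z_0^2}<0.70 .$$
If $A\le2\pi$, then $w\ge J+(A-\pi)/(2z_0^2)>E_\lambda$. If $A>2\pi$, then $w\ge\min\{\pi/2,\ \pi/z_0^2\}>0.78>E_\lambda$.

This completes the proof of Proposition 4. ∎

## 6. Proofs of Theorems C and A

**Proof of Theorem C.** Take $r=0$. Then (8) and Proposition 4 give
$$\operatorname{vol}M\ge\rho_0|\partial M|+kc_0,$$
and $|\partial M|=2\pi|\chi(\partial M)|$.

For equality, take $n$ copies of $T$ and $k$ blocks with $r=0$. Pair their internal faces, which are ideal triangles, so that the result is connected and orientable. It is complete, because the cross-sections at the degenerate edges are Euclidean rectangles that close up into annuli. It has $|\chi(\partial M)|=2(n+k)$ and volume $nv_8+5kv_3$. ∎

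**Proof of Theorem A.** Let $2r_M>0$ be the least distance between boundary planes. We have $|\partial M|=4\pi(g-1)$. For any parameter $r$, put
$$\delta=\pi/3-(g-k)\alpha-k\beta.$$
Then
$$|\partial M|=(g-k)(4\pi-12\alpha)+k(4\pi-12\beta)-12\delta. \tag{16}$$

*Case 1: $r_M\ge r_{g,k}$.* Take $r=r_{g,k}$ and $\lambda=\rho$, so that $\delta=0$. By (8), Proposition 4, (9) and (16),
$$\operatorname{vol}M\ge\rho|\partial M|+kE_\rho=(g-k)V+kU=V_{g,k}.$$

*Case 2: $r_M<r_{g,k}$.* Take $r=r_M$, which is attained, and $\lambda=\rho_0$. Now $\delta>0$, and
$$4\pi k\Big(1-\frac\beta\alpha\Big)-\big(|\partial M|-4\pi a\big)=\frac{4\pi\delta}{\alpha}.$$
The same four statements give
$$\begin{aligned}\operatorname{vol}M&\ge(g-k)V+kU-12\rho\delta+(\rho-\rho_0)\frac{4\pi\delta}\alpha\\&=(g-k)V+kU-\frac{v_8-V}{\alpha}\,\delta\\&\ge(g-k)V+kU-6r\delta .\end{aligned}$$
By (1),
$$(g-k)V+kU-V_{g,k}=\int_r^{r_{g,k}}6t\;d\big((g-k)\alpha(t)+k\beta(t)\big)>6r\delta.$$
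So $\operatorname{vol}M>V_{g,k}$ in this case.

*Equality.* Members of $\mathcal M_{g,k}$ have volume $V_{g,k}$. Conversely, suppose $\operatorname{vol}M=V_{g,k}$. Then we are in Case 1, and $\mathcal E_\rho(M)=kE_\rho$. So $M$ has exactly $k$ cusps, each hexagonal with minimal distance $2$, and $W$ has no volume outside their neighbourhoods.

Since $W$ is open, every component of its lift is the region above the lattice balls of some cusp. A shortest path from a point of this region to $\partial\widetilde M$ leaves the region at height at least $z_*$. The exit point lies on the ball of the plane where the path ends, so that ball is a lattice ball. Hence points of the region have at most three nearest boundary planes.

By Lemma 2, every vertex of the cut locus of $\partial\widetilde M$ is therefore at distance exactly $t_3$ from exactly four planes, and these planes are at mutual distance $2r$.

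We now use Kojima's canonical decomposition ([Ko]; see also [FP]), which is dual to this cut locus. It has one compact cell for each vertex, spanned by the nearest planes. Its other cells are cones from a cusp, one for each Delaunay cell of the centres of the largest hemispheres at that cusp.

In our case the decomposition consists of copies of $T$ and $2k$ copies of $T'$. By (16), there are $g-k$ copies of $T$. The dihedral angles at compact internal edges sum to $6(g-k)\alpha+6k\beta=2\pi$, so there is exactly one such edge.

Every component of $\partial M$ contains an end of this edge. If its ends lay on different components, the three truncation planes meeting a hexagonal face would lie over pairwise different components. This is impossible with only two components.

So $\partial M$ is connected of genus $g$, and $M$ has an ideal triangulation with $g+k$ tetrahedra. That is, $M\in\mathcal M_{g,k}$. ∎

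## 7. Proof of Theorem B

Part 1 follows from Theorem A, the monotonicity of $V_{g,k}$ in $g$, and the fact that $|\mathcal M_{2,1}|=|\mathcal M_{2,2}|=1$ (see [EFM]).

For part 2, we close up the chains of [EFM, §3] using the gluings that produce more than one compact edge.

**General blocks.** Let $\beta_1,\beta_2,\beta_3\in(0,\pi/2)$ have sum less than $\pi$. There is a unique $t\in(0,1)$ for which the angles $\gamma_i=\arccos(t\cos\beta_i)$ sum to $\pi$. Take a Euclidean triangle with angles $\gamma_i$ and circumradius $\mu=(1-t^2)^{-1/2}$. Its sides have lengths $2\mu\sin\gamma_i>2$.

Place unit hemispheres at its vertices, and place the hemisphere of radius $\sqrt{\mu^2-1}$ at its circumcentre. The last hemisphere is orthogonal to the other three. The region above the triangle and the four hemispheres is a tetrahedron with one ideal and three truncated vertices. Its compact internal edges have dihedral angles $\beta_i$, since
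$$\frac{\mu\cos\gamma_i}{\sqrt{\mu^2-1}}=\cos\beta_i.$$

The triangle and its image under a half-turn tile a torus. The two tetrahedra above them form a block with one complete cusp and two free hexagonal faces. It has three compact edges, labelled $1,2,3$, with angles $2\beta_i$. Its truncation surface is connected.

The vertical edges have equal lengths when measured to a horosphere, and their angles have constant sum. So they contribute nothing to Schläfli's formula, and the volume of the block is strictly decreasing in each $\beta_i$.

**Closing the chain.** Glue $k$ congruent blocks in a row along their hexagonal faces, preserving labels. The two free faces of a block carry the same cyclic order of labels. So in an oriented chain, consecutive blocks are mirror images. The chain therefore closes up orientably by an even permutation of the labels when $k$ is even, and by an odd one when $k$ is odd (compare [EFM, Remark 3.3]).

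- For even $k\ge4$, take $\beta_1=\beta_2=\beta_3=\pi/k$ and close up by the identity.
- For odd $k\ge3$, take $\beta_1=\pi/k$ and $\beta_2=\beta_3=\pi/(2k)$, and close up by the transposition $(2\,3)$.

In both cases $\sum\beta_i<\pi$, the gluings are isometries, and every edge has total angle $2\pi$. We obtain a hyperbolic manifold $N_k$ with $k$ cusps and connected compact geodesic boundary. By area, the boundary has genus $k-2$ for even $k$ and $k-1$ for odd $k$.

Every $\beta_i$ exceeds $\pi/(3k)$, which is the angle defining $V_{k,k}$. Therefore
$$\operatorname{vol}N_k<V_{k,k}\le V_{g,k}\qquad\text{for all }g\ge k.\qquad∎$$
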